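\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\Trace}{\mathrm{Trace}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\eps}{\epsilon}
\newcommand{\kb}{\overline{k}}

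\begin{document}
\title[Roots of Frobenius and the Weil bound]
{Roots of Frobenius and the Weil bound for polynomials with few digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weil's bound for an exponential sum over a field of $q=p^n$ elements says nothing once the
degree of the polynomial exceeds $\sqrt q$. Suppose that $n$ is prime and that the nonzero
base $p$ digits of the exponents occupy $r$ places. We prove that, unless its summand is
constant, the sum is at most $3\sqrt q\,p^{20n^{1-1/r}}$, whatever the degree. In this
generality only a small power saving was known. We also treat composite $n$, and
hypergeometric sums in any number of variables. For polynomials in $x$ and one Galois
conjugate of $x$, we show that the true loss over $\sqrt q$ is $p^{\Theta(\sqrt n)}$. All
these results come from an integrality theorem for weights: in the trace formula for a
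$b^{\rm th}$ root of Frobenius, with $b$ prime to $n$, the eigenvalues of fractional weight
cancel exactly.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In all that follows, $p$ is a prime ($p=2$ is allowed), $k$ is a field with $q=p^n$ elements,
$\psi$ is a nontrivial additive character of $\F_p$, and $\psi_k:=\psi\circ\Trace_{k/\F_p}$.
In \cite{KT}, Katz and Tiep study the sums
$$\sum_{x\in k}\psi_k\bigl(x^{Q^a+1}+tx^{Q^c+1}\bigr),\qquad Q=p^f,\quad a>c>0,$$
and identify their monodromy groups, for $p$ odd and suitable $(a,c)$, as finite symplectic
and unitary groups. Their arithmetic input is the remark of van der Geer and van der Vlugt
\cite{GV} that the trace of such a polynomial is a quadratic form. One consequence of that
remark lies far outside the range of the Weil bound: if $f$ is prime to $n$, these sums are at
most $p^a\sqrt q$, no matter how large $Q$ is. One may ask whether this is a privilege of
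quadratic forms and of the Weil representation. We show that it is not. Up to a factor
$q^{o(1)}$, and barring interference from large subfields, it depends only on the exponents
having few nonzero digits in base $p$.

The sums we consider have the following shape. We take arbitrary automorphisms
$\sigma_1,\ldots,\sigma_r$ of $k$ and a polynomial $F$ over $k$ in $r$ variables, of degree
at most $D$, and we form
$$S=\sum_{x\in k}\psi_k\bigl(F(\sigma_1x,\ldots,\sigma_rx)\bigr).$$
As a polynomial in $x$, the argument of $\psi_k$ may have degree close to $q$. When $n$ is
prime, we prove that either the summand is constant or
\begin{equation}\label{eq:main}
|S|\le 3\,q^{\frac12+5\delta^{1/r}},\qquad \delta:=\frac{\log(4pD)}{\log q}.
\end{equation}
There is no nondegeneracy hypothesis on $F$, and none on the $\sigma_j$.

The closest earlier result is that of Kaufman and Lovett \cite{KaLo}. For boundedly many
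monomials of bounded digit sum they obtain $q^{1-\gamma}$ with a small $\gamma>0$. Their
theorem allows any $n$, and an additional polynomial of degree almost $\sqrt q$. Sum-product
methods, as in \cite{BC}, also give small power savings. One can instead view $S$ as a sum in
$n$ variables over $\F_p$, cf.\ \cite{MK}, \cite{RL}, but the Betti numbers are then
exponential in $n$. The Lang--Weil estimates of Hils, Hrushovski, Ye and Zou \cite{HHYZ} for
equations in $x$ and $x^Q$ require $k$ to be much larger than $Q$.

The proof has two steps. For $b$ prime to $n$, the automorphism $x\mapsto x^p$ of $k$ has a
unique $b^{\rm th}$ root $\tau$, and for a well chosen $b$ all the $\sigma_j\sigma_1^{-1}$ are
small powers of $\tau$. Then $S$ is a sum over the fixed points of an endomorphism $\Phi$ of
$\A^b$ whose $b^{\rm th}$ power is Frobenius, and the Betti numbers are only $q^{o(1)}$. Such
endomorphisms are familiar. They define the Suzuki and Ree groups \cite[\S11]{DL}, and related
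constructions occur in Dobbertin's multivariate method \cite{Do}, in Faltings' treatment of
partial zeta functions \cite{Wan}, and in the model theory of difference fields \cite{RT}.
However, Deligne's theorem allows $\Phi$ eigenvalues of size $q^{w/2b}$ for every $w<2b$, so
it saves only $q^{1/2b}$. The second step, which to our knowledge is new, is that the
eigenvalues with $b\nmid w$ contribute nothing. Indeed $S$ lies in a CM field and they do not,
so they disappear when we average over a Galois group.

The integrality theorem for weights is Theorem \ref{thm:weights}, and its form for exponential
sums is Theorem \ref{thm:tau}. Our main results in one variable are Theorem \ref{thm:main},
which contains \eqref{eq:main}, Corollary \ref{cor:digits} on polynomials with few digits, and
Theorem \ref{thm:allfields}, which allows $n$ to have small prime factors. Theorem
\ref{thm:hyp} gives square root cancellation for hypergeometric sums in $m$ variables. In
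Theorem \ref{thm:sharp} we use a monodromy computation to show that the exponent $1/r$ in
\eqref{eq:main} is optimal for $r=2$. We do not know whether it is optimal for $r\ge3$.

\section{A miscellany on Weil numbers, Betti numbers, and approximation}
We fix a prime $\ell\ne p$ and an isomorphism $\overline{\Q_\ell}\cong\C$. A \emph{$q$-Weil
number of weight $w$} is an algebraic number all of whose conjugates have absolute value
$q^{w/2}$. In this definition $w$ is always an \textbf{integer}.

Let $\K\subset\C$ be the field of algebraic numbers $z$ such that
$g(\overline z)=\overline{g(z)}$ for all $g\in\Gal(\overline\Q/\Q)$. It is the union of all CM
fields. It contains every Weil number $z$, because $\overline z=q^w/z$ and the same relation
holds for each conjugate of $z$. In particular it contains all roots of unity.

\begin{lem}\label{lem:CM}
Let $b\ge1$ be prime to $n$. Let $\alpha_1,\ldots,\alpha_B$ be complex numbers such that
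$\alpha_\nu^b$ is a $q$-Weil number of weight $w_\nu$, and let $\eps_\nu=\pm1$.
\begin{itemize}
\item[(i)] If $\alpha_\nu\in\K$, then $b$ divides $w_\nu$, so that $\alpha_\nu$ is a $q$-Weil
number of weight $w_\nu/b$.
\item[(ii)] If $S:=\sum_\nu\eps_\nu\alpha_\nu$ lies in $\K$, then
$S=\sum_{\nu:\,\alpha_\nu\in\K}\eps_\nu\alpha_\nu$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Put $\beta:=\alpha_\nu\overline{\alpha_\nu}=q^{w_\nu/b}$. For every
$g\in\Gal(\overline\Q/\Q)$ we have $g(\beta)=|g(\alpha_\nu)|^2=q^{w_\nu/b}=\beta$. Hence
$p^{nw_\nu/b}$ is rational. Thus $b$ divides $nw_\nu$, and so it divides $w_\nu$.

(ii) The field $\K$ contains the $b^{\rm th}$ roots of unity and all the $\alpha_\nu^b$. So
$\K(\alpha_1,\ldots,\alpha_B)/\K$ is a finite Galois extension, and for each $\nu$ the map
$g\mapsto g(\alpha_\nu)/\alpha_\nu$ is a character of its Galois group. This character is
trivial exactly when $\alpha_\nu\in\K$. Now average the identity
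$S=\sum_\nu\eps_\nu g(\alpha_\nu)$ over $g$.
\end{proof}

We will use Katz's bound \cite[Theorem 12]{Ka-Betti} in the following weakened form. Better
constants for $e=0$ are in \cite{WZ}.

\begin{thm}[Katz]\label{thm:betti}
Let $X\subset\A^N_k$ be defined by the vanishing of $s$ polynomials and the nonvanishing of
$e$ polynomials $h_1,\ldots,h_e$. Let $f$ be one more polynomial, and suppose that all these
polynomials have degree at most $\Delta$. For any characters $\chi_j$ of $k^\times$,
$$\sum_i\dim H^i_c\Bigl(X_{\kb},\,\sL_{\psi(f)}\otimes\bigotimes_j\sL_{\chi_j(h_j)}\Bigr)
\le 3\bigl((e+2)(\Delta+1)\bigr)^{N+s}.$$
\end{thm}

Write $\varphi$ for the automorphism $x\mapsto x^p$ of $k$. For $b\ge1$ prime to $n$, write
$\tau_b$ for the unique automorphism of $k$ with $\tau_b^b=\varphi$. Thus
$\varphi^c=\tau_b^a$ whenever $a\equiv bc\pmod n$. For $n\ge2$, let $\lambda(n)$ be the least
prime factor of $n$. We call a tuple $(\sigma_1,\ldots,\sigma_r)$ of automorphisms of $k$
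\emph{$L$-admissible} if each of the automorphisms
$$\varphi^{h_0}\sigma_1^{h_1}\cdots\sigma_r^{h_r},\qquad |h_j|\le L,$$
either is the identity or has order greater than $L$. If $\lambda(n)>L$, every tuple is
$L$-admissible.

\begin{lem}\label{lem:approx}
Let $n\ge2$, let $\sigma_1,\ldots,\sigma_r$ be automorphisms of $k$, and let $M\ge1$ be an
integer.
\begin{itemize}
\item[(i)] If $M^{r-1}<\lambda(n)$, there exists $b\le M^{r-1}$, prime to $n$, such that
$\sigma_j=\sigma_1\tau_b^{a_j}$ with $|a_j|<n/M$ for all $j$.
\item[(ii)] Suppose $M\ge2$. There is an $L$, depending only on $r$ and $M$, with the
following property. If $(\sigma_1,\ldots,\sigma_r)$ is $L$-admissible, there exists $b<n/M$,
prime to $n$, such that $\sigma_j=\tau_b^{a_j}$ with $|a_j|<n/M$ for all $j$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\sigma_j=\varphi^{c_j}$, and let $\|\cdot\|$ be the distance to the nearest integer.

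(i) By Dirichlet's box principle there is $1\le b\le M^{r-1}$ with $\|b(c_j-c_1)/n\|<1/M$ for
all $j$. It is prime to $n$ because $b<\lambda(n)$.

(ii) Put $c_0:=1$ and $c:=(c_0,\ldots,c_r)$. Consider the trigonometric polynomial
$$P(\xi_0,\ldots,\xi_r):=\prod_{j=0}^r\cos^{2T}(\pi\xi_j)-\cos^{2T}(\pi/M)
=\sum_{|h_j|\le T}\gamma_h\exp(2\pi i\,h\cdot\xi).$$
It can be positive only where all $\|\xi_j\|<1/M$. The $\gamma_h$ with $h\ne0$ are
nonnegative, with sum at most $1$, while
$\gamma_0\ge(2T+1)^{-r-1}-\cos^{2T}(\pi/M)$. Choose $T$ so that $\gamma_0>0$. Then choose
$L\ge T$ so that $\#(\Z/o\Z)^\times>1/\gamma_0$ for all $o>L$.

Average $P(bc/n)$ over $b\in(\Z/n\Z)^\times$. If $h\cdot c$ has order $o$ in $\Z/n\Z$, the
term indexed by $h$ contributes $\gamma_h\mu(o)/\#(\Z/o\Z)^\times$, with $\mu$ the M\"obius
function. By hypothesis $o=1$ or $o>L$, so the average is positive. Hence some unit $b$ has
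$\|bc_j/n\|<1/M$ for $0\le j\le r$. Since $c_0=1$, one of $\pm b$ has a representative in the
interval $(0,n/M)$.
\end{proof}

\section{Roots of Frobenius: generalities}
In this section $X$ is a quasi-projective $k$-scheme, $\Frob$ is its $q$-power Frobenius
endomorphism, and $\Phi:X\to X$ is a $k$-morphism with
$$\Phi^b=\Frob,\qquad \gcd(b,n)=1.$$
By a \emph{$\Phi$-sheaf} we mean a lisse $\overline{\Q_\ell}$-sheaf $\sF$ on $X$, all of whose
Frobenius eigenvalues are Weil numbers of weight zero, together with an isomorphism
$u:\Phi^\star\sF\to\sF$ on $X_{\kb}$ whose $b$-fold iterate is the canonical isomorphism
$\Frob^\star\sF\to\sF$. Then $\Phi$ acts on each $H^i_c(X_{\kb},\sF)$, and its $b^{\rm th}$
power is the geometric Frobenius. For $h\ge1$ the set $\Fix(\Phi^h)\subset X(\kb)$ is finite,
being contained in $X(\F_{q^h})$. We put
$$S_h:=\sum_{x\in\Fix(\Phi^h)}\Trace(\Phi^h|\sF_x),\qquad
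B(X,\sF):=\sum_i\dim H^i_c(X_{\kb},\sF).$$

\begin{lem}\label{lem:trace}
For all $h\ge1$ we have $S_h=\sum_i(-1)^i\,\Trace(\Phi^h|H^i_c(X_{\kb},\sF))$.
\end{lem}

\begin{proof}
Embed $X$ in a projective space $P$ over $k$. Define an immersion $\iota:X\to P^b$ and an
endomorphism $\Psi$ of $P^b$ by
$$\iota(x):=(x,\Phi x,\ldots,\Phi^{b-1}x),\qquad
\Psi(y_0,\ldots,y_{b-1}):=(y_1,\ldots,y_{b-1},\Frob\,y_0).$$
Then $\Psi\iota=\iota\Phi$ and $\Psi^b=\Frob$. Both $\Phi$ and $\Psi$ are bijective on
$\kb$-points. So $\Psi^{-1}(\iota X)=\iota X$ as sets, and $u$ extends by zero to
$\Psi^\star\iota_!\sF\to\iota_!\sF$.

Apply the Lefschetz--Verdier formula to $\Psi^h$ and $\iota_!\sF$ on the proper variety $P^b$.
Varshavsky's theorem \cite{Va} says that the local term at a fixed point is the trace on the
stalk, provided that $1$ is not an eigenvalue of the tangent map there. In our case the
tangent map is nilpotent, because $(\Psi^h)^b=\Frob^h$.
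\end{proof}

\begin{thm}\label{thm:weights}
Let $\sF$ be a $\Phi$-sheaf. There are $q$-Weil numbers $\alpha_\nu$, at most $B(X,\sF)$ of
them, and signs $\eps_\nu$, such that
$$S_h=\sum_\nu\eps_\nu\alpha_\nu^h\quad\text{for every $h\ge1$ prime to $b$.}$$
The $\alpha_\nu$ are those eigenvalues of $\Phi$ on the groups $H^i_c(X_{\kb},\sF)$ which lie
in $\K$. An $\alpha_\nu$ which occurs in degree $i$ has sign $(-1)^i$, and its weight is an
integer $\le i/b$.
\end{thm}

\begin{proof}
If $\alpha$ is an eigenvalue of $\Phi$ on $H^i_c$, then $\alpha^b$ is a $q$-Weil number of
weight at most $i$, by \cite[3.3.4]{De-W2}. An eigenvalue of $\Phi^h$ on a stalk $\sF_x$ is a
$b^{\rm th}$ root of a Weil number of weight zero, so it is itself such a number. Hence
$S_h\in\K$. Apply Lemma \ref{lem:CM}(ii), with $q^h$ in place of $q$, to the formula of Lemma
\ref{lem:trace}. It leaves only the terms with $\alpha^h\in\K$. Since $\alpha^b\in\K$ and
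$\gcd(h,b)=1$, these are the terms with $\alpha\in\K$. The assertion about weights is Lemma
\ref{lem:CM}(i).
\end{proof}

\begin{cor}\label{cor:count}
If $X$ is geometrically irreducible, then $d:=\dim(X)/b$ is an integer, and
$$\bigl|\#\Fix(\Phi)-q^d\bigr|\le B(X,\overline{\Q_\ell})\,q^{d-1/2}.$$
\end{cor}

\begin{proof}
The group $H_c^{2\dim X}$ is a line, on which $\Phi$ acts by its degree on $X_{\rm red}$. This
is a positive integer whose $b^{\rm th}$ power is $q^{\dim X}$. So $b$ divides $n\dim X$,
hence $\dim X$, and the degree is $q^d$. Every other $\alpha_\nu$ has integer weight less than
$2d$.
\end{proof}

\begin{rmk}
With $b=2$, the corollary applies to subvarieties stable under the endomorphisms which define
the Suzuki and Ree groups. There Deligne's theorem alone gives the error $q^{d-1/4}$.
\end{rmk}

\section{Local systems attached to $\tau$-polynomials}\label{sec:tau}
We now fix $b$ prime to $n$ and write $\tau:=\tau_b$. Let $x_0,x_1,x_2,\ldots$ be $m$-tuples
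of variables. A \emph{$\tau$-polynomial} in $m$ variables, of order $\le a$ and degree
$\le D$, is a polynomial $P$ over $k$ of degree $\le D$ in the entries of $x_0,\ldots,x_a$. We
always take $D\ge1$. The value of $P$ at $x\in k^m$ is
$$P(x):=P(x,\tau x,\ldots,\tau^ax).$$
One may think of $\tau x$ as $x^{p^{1/b}}$, and of $P$ as a polynomial with exponents in
$\Z[p^{1/b}]$.

Let $R:=k[x_0,\ldots,x_{b-1}]$ be the coordinate ring of $\A^{mb}$. We give every $x_i$ a
meaning in $R^m$ by the rule
$$x_{i+b}:=x_i^p\quad\text{(entry by entry)}.$$
In this way each $\tau$-polynomial defines an element of $R$. Extend $\tau$ from $k$ to a ring
endomorphism of $R$ by $\tau(x_i):=x_{i+1}$. Then $\tau^b$ is the $p^{\rm th}$ power map of
$R$, as one checks on $k$ and on the generators. The endomorphism $\tau^n$ is $k$-linear, so
it is the pullback by a $k$-morphism
$$\Phi:\A^{mb}\to\A^{mb},\qquad (x_0,\ldots,x_{b-1})\mapsto(x_n,\ldots,x_{n+b-1}).$$
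For $P\in R$ put $P_i:=\tau^i(P)$. Thus
\begin{equation}\label{eq:Pi}
P_{i+b}=P_i^p,\qquad P_i\circ\Phi=P_{i+n},\qquad \Phi^b=\Frob.
\end{equation}

\begin{lem}\label{lem:Phi}
Let $P$ be a $\tau$-polynomial of order $\le a$ and degree $\le D$.
\begin{itemize}
\item[(i)] The map $x\mapsto[x]:=(x,\tau x,\ldots,\tau^{b-1}x)$ is a bijection
$k^m\to\Fix(\Phi)$, and the value of $P_i$ at $[x]$ is $\tau^i(P(x))$.
\item[(ii)] The morphism $[P]:=(P_0,\ldots,P_{b-1}):\A^{mb}\to\A^b$ commutes with $\Phi$, and
carries $[x]$ to $[P(x)]$.
\item[(iii)] For $0\le i<b$, the element $P_i$ of $R$ has degree at most
$Dp^{\lceil a/b\rceil}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) A fixed point is a sequence $(x_i)_{i\ge0}$ in $\kb^{\,m}$ with $x_{i+b}=x_i^p$ and
$x_{i+n}=x_i$. Then $x_i^q=x_{i+nb}=x_i$, so $x_i\in k^m$. Choose $c\ge1$ with
$cb\equiv1\pmod n$. Then $\tau=\varphi^c$ on $k$, and $x_{i+1}=x_{i+cb}=\tau x_i$. Conversely,
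each $[x]$ is fixed. Evaluation at $[x]$ commutes with $\tau$, which gives the last claim.

Part (ii) follows from \eqref{eq:Pi} and (i). For (iii), note that $P_i$ involves only the
$x_j$ with $j\le a+b-1$, and that $x_j$ has degree $p^{\lfloor j/b\rfloor}$.
\end{proof}

\begin{lem}\label{lem:rankone}
Let $\Gamma$ be $\G_a$ or $\G_m$, and let $\theta$ be a character of $\Gamma(k)$. There is a
$\Phi$-sheaf $\sN_\theta$ of rank one on $\Gamma^b\subset\A^b$ such that $\Phi$ acts on the
stalk at $[y]$ by $\theta(y)$. Its underlying sheaf is
$\sL_{\theta_0}\boxtimes\cdots\boxtimes\sL_{\theta_{b-1}}$, where each $\theta_i$ is the
composite of $\theta$ with a power of $\varphi$. For $\theta=\psi_k$ this is
$\sL_{\psi(y_0+\cdots+y_{b-1})}$.
\end{lem}

\begin{proof}
The map $\Phi$ is an endomorphism of the algebraic group $\Gamma^b$, which we write
additively. Put $\Sigma:=1+\Phi+\cdots+\Phi^{b-1}$, so that $\Frob-1=(\Phi-1)\Sigma$. Hence
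$\Phi-1$ is an \'etale isogeny. It is a torsor under $\Fix(\Phi)\cong\Gamma(k)$. Let
$\sN_\theta$ be its pushout by $\theta^{-1}$, as in the usual construction from the Lang
torsor \cite[\S1]{De-ST}.

The action of $\Phi$ on the total space commutes with translation by $\Fix(\Phi)$, and its
$b^{\rm th}$ power is $\Frob$. This makes $\sN_\theta$ a $\Phi$-sheaf. On the fibre over
$[y]$, the map $\Phi$ is translation by $[y]$, which gives the action on the stalk.

Finally, $\Sigma$ maps the Lang torsor $\Frob-1$ to our torsor. So $\sN_\theta$ is the sheaf
attached to the character $g\mapsto\theta\bigl(\sum_{j<b}g_{jn}\bigr)$ of $\Gamma^b(k)$. Here
$jn$ runs through all residues $i$ modulo $b$, and $g_{jn}$ is the image of $g_i$ under a
power of $\varphi$.
\end{proof}

\begin{thm}\label{thm:tau}
Let $F,G_1,\ldots,G_s,H_1,\ldots,H_e$ be $\tau$-polynomials in $m$ variables, of order $\le a$
and degree $\le D$, and let $\chi_1,\ldots,\chi_e$ be characters of $k^\times$. Put
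\begin{equation}\label{eq:S}
S:=\sum_x\psi_k(F(x))\prod_j\chi_j(H_j(x)),
\end{equation}
the sum being over those $x\in k^m$ at which every $G_j$ vanishes and no $H_j$ vanishes. Put
$$B:=3\bigl(2(eb+2)pD\bigr)^{(m+s)b}\,p^{(m+s)a}.$$
\begin{itemize}
\item[(i)] $S$ is a sum of at most $B$ $q$-Weil numbers.
\item[(ii)] If $m=1$ and $s=0$, then either the summand is constant on the range of summation,
or $|S|\le B\sqrt q$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Define
\begin{equation}\label{eq:XL}
X:=\bigcap_j[G_j]^{-1}(0)\cap\bigcap_j[H_j]^{-1}(\G_m^b),\qquad
\sL:=[F]^\star\sN_{\psi_k}\otimes\bigotimes_j[H_j]^\star\sN_{\chi_j}.
\end{equation}
By Lemmas \ref{lem:Phi} and \ref{lem:rankone}, $X$ is stable under $\Phi$, the sheaf $\sL$ is
a $\Phi$-sheaf on $X$, and $S=S_1$. Apply Theorem \ref{thm:betti} with $mb$ variables, $sb$
equations, $eb$ Kummer factors, and $\Delta:=Dp^{\lceil a/b\rceil}$. Since
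$\Delta+1\le2\Delta$ and $\Delta^b\le(pD)^bp^a$, we get $B(X,\sL)\le B$. Now use Theorem
\ref{thm:weights}, absorbing the signs into the Weil numbers.

(ii) Here $X$ is open in $\A^b$, and we may suppose it nonempty. If
$H^{2b}_c(X_{\kb},\sL)\ne0$, then $\sL$ is constant on the connected scheme $X_{\kb}$. In that
case $u$ is multiplication by a scalar, and the summand is constant. Otherwise the cohomology
lies in degrees $i<2b$. The weights of the $\alpha_\nu$ are then integers less than $2$, hence
at most $1$.
\end{proof}

For $b=1$, part (ii) is the Weil bound, up to the value of the constant. For any fixed $b$,
$a$ and $D$, the constant $B$ is independent of $n$. So polynomials with fixed exponents in
$\Z[p^{1/b}]$ obey the bound $O(\sqrt q)$. Their sums also vary with $n$ just as ordinary
exponential sums do.

\begin{cor}\label{cor:zeta}
Fix $b$, and a $\tau$-polynomial $F$ in $m$ variables with coefficients in $\F_p$. There are
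finitely many $p$-Weil numbers $\alpha_\nu$ and signs $\eps_\nu$ such that, for every field
$k$ whose degree $n$ is prime to $b$,
$$\sum_{x\in k^m}\psi_k(F(x))=\sum_\nu\eps_\nu\alpha_\nu^n.$$
\end{cor}

\begin{proof}
Make the construction above over $\F_p$, obtaining $\Phi$ and $\sN_\psi$. The endomorphism
attached to $k$ is $\Phi^n$. For $y\in k$, it acts on the fibre of $\Phi-1$ over $[y]$ as
translation by $(1+\Phi+\cdots+\Phi^{n-1})[y]=[\Trace_{k/\F_p}(y)]$. So our sum is the sum
$S_n$ attached to $[F]^\star\sN_\psi$, and Theorem \ref{thm:weights} applies.
\end{proof}

\section{The Weil bound in large degree: one variable}
From now on $n\ge2$. We are given automorphisms $\sigma_1,\ldots,\sigma_r$ of $k$, and we
choose $b$ to suit them. Suppose that $b$ and the $a_j$ are as in either part of Lemma
\ref{lem:approx}. Subtracting the least $a_j$ from all of them, we find one automorphism
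$\rho$ with
\begin{equation}\label{eq:rho}
\sigma_j=\tau_b^{a'_j}\rho,\qquad 0\le a'_j\le 2n/M.
\end{equation}
So a polynomial of degree $\le D$ in $\sigma_1x,\ldots,\sigma_rx$ is a $\tau_b$-polynomial in
the variable $\rho x$, of degree $\le D$ and of order $\le2n/M$.

\begin{thm}\label{thm:main}
Let $F\in k[X_1,\ldots,X_r]$ have degree at most $D$, let $\sigma_1,\ldots,\sigma_r$ be any
automorphisms of $k$, and put $f(x):=F(\sigma_1x,\ldots,\sigma_rx)$. Define
$$\delta:=\max\Bigl(\frac1{\lambda(n)},\ \frac{\log(4pD)}{\log q}\Bigr).$$
If $\psi_k\circ f$ is not constant, then
$$\Bigl|\sum_{x\in k}\psi_k(f(x))\Bigr|\le3\,q^{\frac12+5\delta^{1/r}}.$$
\end{thm}

\begin{proof}
We may assume $\delta<1$. Put $M:=\lfloor\delta^{-1/r}\rfloor$. Then
$$M^{r-1}\le\lambda(n)^{(r-1)/r}<\lambda(n),\qquad \delta M^{r-1}\le\delta^{1/r},\qquad
2/M\le4\delta^{1/r}.$$
Take $b\le M^{r-1}$ from Lemma \ref{lem:approx}(i). By \eqref{eq:rho}, Theorem
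\ref{thm:tau}(ii) applies with $e=0$ and with
$$B\le3(4pD)^b\,p^{2n/M}\le3\,q^{\delta M^{r-1}+2/M}\le3\,q^{5\delta^{1/r}}.\qedhere$$
\end{proof}

When $n$ is prime, the second term in the definition of $\delta$ is the larger, and we obtain
\eqref{eq:main}.

\begin{cor}\label{cor:digits}
Let $f\in k[x]$ be a polynomial of any degree. Suppose that there are $r$ places outside of
which the base $p$ digits of all the exponents of $f$ vanish. If $\psi_k\circ f$ is not
constant, then
$$\Bigl|\sum_{x\in k}\psi_k(f(x))\Bigr|\le3\,q^{\frac12+20\lambda(n)^{-1/r}}.$$
In particular, for $n$ prime the sum is at most $3\sqrt q\,p^{20n^{1-1/r}}$, which is
$q^{1/2+o(1)}$ as long as $r=o(\log n)$.
\end{cor}

\begin{proof}
If the places are $c_1,\ldots,c_r$, take $\sigma_j=\varphi^{c_j}$ and $D=rp$. Then
$4pD\le p^{4+\log_2r}\le p^{4^r}$, so $\delta\le4^r/\lambda(n)$.
\end{proof}

For example, let $p=2$, let $n$ be prime, and let $0<d<2^n-1$ have binary weight $w\ge2$.
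Then each Boolean function $\Trace(cx^d)$ which is not affine has all its Walsh coefficients
bounded by $2^{n/2+O(n^{1-1/w})}$. (Remove the factors of $2$ from $d$, so that the linear
term needs no new place.)

\begin{rmk}
Some hypothesis is needed when $n$ has small prime factors. Let $p$ be odd and let $\sigma$
have order $o\ge2$. The quadratic form $\Trace((\sigma x-x)^2)$ is nonzero, because the
minimal polynomial $X^o-1$ of $\sigma$ does not divide $(X-1)^2$. Its radical contains the
fixed field of $\sigma$, so its exponential sum has absolute value at least
$q^{1/2+1/(2o)}$. The next theorem shows that nontrivial automorphisms of small order are the
only possible source of trouble.
\end{rmk}

\begin{thm}\label{thm:allfields}
Given $r$, $D$ and $\eps>0$, there exists $L$, independent of $p$ and $n$, with the following
property. Let $f$ be as in Theorem \ref{thm:main}, with $(\sigma_1,\ldots,\sigma_r)$
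$L$-admissible. If $\psi_k\circ f$ is not constant, then
$|\sum_{x\in k}\psi_k(f(x))|\le3q^{1/2+\eps}$.
\end{thm}

\begin{proof}
Choose $M\ge2$ with $(5+\log_2D)/M\le\eps$, and take $L$ and $b$ from Lemma
\ref{lem:approx}(ii). In Theorem \ref{thm:tau}(ii) we then have
$B\le3(4pD)^{n/M}p^{2n/M}\le3q^\eps$.
\end{proof}

The same choice of $b$ handles multiplicative characters, equations, and more variables.

\begin{thm}\label{thm:general}
Given $m,s,e,r$ and $\eps>0$, there exists $\eta>0$ with the following property. Suppose that
$\lambda(n)\ge1/\eta$ and $pD\le q^\eta$. Let $S$ be the sum \eqref{eq:S}, where now $F$, the
$G_j$ and the $H_j$ are polynomials of degree $\le D$ in the entries of
$\sigma_1x,\ldots,\sigma_rx$, for any automorphisms $\sigma_j$. Then $S$ is a sum of at most
$q^\eps$ $q$-Weil numbers. If $m=1$, $s=0$, and the summand is not constant, then
$|S|\le q^{1/2+\eps}$.
\end{thm}

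\begin{proof}
Choose $M$ with $2(m+s)/M\le\eps/2$, and require $1/\eta>M^{r-1}$. Take $b\le M^{r-1}$ from
Lemma \ref{lem:approx}(i). Since $pD\ge2$, the constant in Theorem \ref{thm:tau} satisfies
$B\le(pD)^Cq^{\eps/2}$, with $C$ depending only on $m,s,e,r,M$. So $B\le q^\eps$ once
$\eta\le\eps/(2C)$.
\end{proof}

\section{The Weil bound in large degree: hypergeometric sums}
For integers $d_1,\ldots,d_m$, characters $\chi_1,\ldots,\chi_m$ of $k^\times$, and
$t\in k^\times$, put
$$\Hyp(t):=\sum_{\substack{z_1,\ldots,z_m\in k^\times\\ z_1^{d_1}\cdots z_m^{d_m}=t}}
\psi_k(z_1+\cdots+z_m)\,\chi_1(z_1)\cdots\chi_m(z_m).$$
These are trace functions of hypergeometric sheaves, and the sheaves of \cite[\S3]{KT} have
$m=2$. The classical estimate is $q^{(m-1)/2}$ times the rank, which is in general of the size
of $\max|d_\mu|$. We remove this factor for exponents of the form
$$d_\mu=\sum_{j=1}^re_{\mu j}\,p^{c_j},\qquad c_j\ge0,\quad e_{\mu j}\in\Z,\quad
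\sum_{\mu,j}|e_{\mu j}|\le D.$$

\begin{thm}\label{thm:hyp}
Given $m$, $r$ and $\eps>0$, there exists $\eta>0$ such that the following statements hold
whenever $\lambda(n)\ge1/\eta$ and $pD\le q^\eta$.
\begin{itemize}
\item[(i)] We have $|\Hyp(t)|\le q^{(m-1)/2+\eps}$ for all $t\in k^\times$, with at most one
exception.
\item[(ii)] If all $e_{\mu j}\ge0$ and all $d_\mu>0$, there is no exception.
\end{itemize}
\end{thm}

The exception in (i) does occur, for instance when $(d_1,d_2)=(1,-1)$, $\chi_1\chi_2=1$ and
$t=-1$.

\begin{proof}
(a) Choose $M$, $\eta$ and $b$ as in the proof of Theorem \ref{thm:general}, for $s=1$, $e=m$
and $\sigma_j=\varphi^{c_j}$. Put $\tau:=\tau_b$ and $N:=mb$. With $\rho$ as in
\eqref{eq:rho}, apply $\rho^{-1}$ to both sides of the equation which defines the range of
summation. This only permutes the values of $t$, so we may suppose that the equation is
$$P(z)=t,\qquad P(z):=\prod_{\mu,j}\tau^{a'_j}(z_\mu)^{e_{\mu j}}.$$
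Write $P=P^+/P^-$ as a quotient of $\tau$-monomials, and let
$$\pi:=[P^+]/[P^-]:\G_m^N\to T:=\G_m^b,$$
a homomorphism of tori. Form $X$ and $\sL$ as in \eqref{eq:XL}, with $F=\sum z_\mu$,
$G_1=P^+-tP^-$ and $H_\mu=z_\mu$. Then $X=\pi^{-1}([t])$, and $B(X,\sL)\le q^\eps$. The sheaf
$\sL$ is defined on all of $\G_m^N$. If $v_1,\ldots,v_N$ are the coordinates there, Lemma
\ref{lem:rankone} gives
$$\sL=\sL_{\psi(v_1+\cdots+v_N)}\otimes\sK,$$
with $\sK$ an external product of Kummer sheaves.

(b) We claim that $H^i_c(\pi^{-1}(y)_{\kb},\sL)=0$ for all $i>N$ and all $y\in T(\kb)$. Work
over $\kb$. Let $T_0$ be the reduced kernel of $\pi$, let $d_0$ be its dimension, and let
$j:T_0\to\A^N$ be the inclusion. The complex $j_!\sK[d_0]$ is semiperverse. So is its Fourier
transform, because that functor is exact for the perverse $t$-structure \cite[1.3.2.3]{La}.
This means that the constructible set
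$$Z_i:=\bigl\{\xi\in\A^N:\ H^i_c(T_0,\sK\otimes\sL_{\psi(\sum\xi_lv_l)})\ne0\bigr\}$$
has dimension at most $N+d_0-i$. The sheaf $\sK$ is geometrically isomorphic to each of its
translates. So for $\xi\in\G_m^N$ the displayed group is isomorphic to $H^i_c(\xi T_0,\sL)$,
which depends only on the coset $\xi T_0$. If it is nonzero, then $Z_i\supset\xi T_0$, whence
$d_0\le N+d_0-i$. Every nonempty fibre of $\pi$ is such a coset, and the claim follows.

(c) Call $y\in T(k)$ \emph{exceptional} if $\Frob$ has an eigenvalue of weight $N$ on
$H^N_c(\pi^{-1}(y)_{\kb},\sL)$. If $[t]$ is not exceptional, then by (b) all the Frobenius
weights on $H^*_c(X_{\kb},\sL)$ are less than $mb$. In Theorem \ref{thm:weights} the
$\alpha_\nu$ then have weight at most $m-1$, and so $|\Hyp(t)|\le q^{(m-1)/2+\eps}$.

It remains to count the exceptional points. For a finite extension $E/k$ and $y\in T(E)$, let
$S_E(y)$ be the sum of the ordinary Frobenius traces of $\sL$ over $\pi^{-1}(y)(E)$. By (b),
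the eigenvalues of weight $N$ all lie in degree $N$, and there are none of greater weight.
Choose a sequence of extensions $E$, of degree tending to infinity, along which
$(\beta/q^{N/2})^{[E:k]}\to1$ for each of the finitely many eigenvalues $\beta$ of weight $N$
at the points of $T(k)$. Along this sequence,
\begin{equation}\label{eq:large}
|S_E(y)|\ge(1-o(1))\,(\#E)^{N/2}\quad\text{for every exceptional }y.
\end{equation}
(Compare the proof of \cite[Proposition 2.1]{KT}.) On the other hand, for each character
$\omega$ of $T(E)$, the sum $\sum_yS_E(y)\omega(y)$ is a product of $N$ Gauss sums over $E$.
By Parseval, $\sum_{y\in T(E)}|S_E(y)|^2\le(\#E)^N$. Hence there is at most one exceptional
point, and (i) is proved.

(d) Under the hypothesis of (ii), let $\kappa:T\to\G_m$ be the product of the coordinates.
Then $\kappa\circ\pi$ is a monomial in which each $v_l$ has a positive exponent. Let $C$ be
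its degree. For $y\in T(k)$ and each character $\omega$ of $T(E)$, the sum
$$\sum_{y'\in T(E),\ \kappa(y')=\kappa(y)}S_E(y')\,\omega(y')$$
is a Kloosterman sum over $E$ in $N$ variables, with multiplicative characters and positive
exponents. By \cite[4.1.1]{Ka-GKM} its absolute value is at most $C(\#E)^{(N-1)/2}$. Multiply
by $\overline{\omega(y)}$ and average over $\omega$. We get $|S_E(y)|\le C(\#E)^{(N-1)/2}$, so
by \eqref{eq:large} the point $y$ is not exceptional.
\end{proof}

\section{Trinomials, special linear groups, and sharpness}
To show that the loss in \eqref{eq:main} is real, we find $t\in k$ for which the additive map
$$\Lambda_t(x):=x^p-x-t\,\tau_b(x)$$
has a kernel of dimension $b$, with $b$ of the order of $\sqrt n$. Formally, $\Lambda_t$ is an
Abhyankar trinomial $x^{Q^b}-tx^Q-x$, cf.\ \cite{Ab}, with $Q=p^{1/b}$. We first compute its
monodromy group.

Let $b\ge3$, and let $W\to\A^b$ be defined, over $(t_0,\ldots,t_{b-1})$, by the equations
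\begin{equation}\label{eq:W}
z_i^p=z_i+t_iz_{i+1}\quad(0\le i<b),\qquad z_b:=z_0^p.
\end{equation}
Substituting the first equation into the last, we write the system as $z^{(p)}=C(t)z$. Here
$z^{(p)}$ is the column of the $z_i^p$, and $\det C(t)=1$. So $W$ is a finite \'etale group
scheme over $\A^b$, that is, an $\F_p$-local system of rank $b$.

Let $W^b$ be the $b$-fold fibre power of $W$. Its points are pairs $(t,Z)$, with $Z$ a square
matrix satisfying $Z^{(p)}=C(t)Z$. Thus $(\det Z)^p=\det Z$, so $\det Z$ is locally constant.
It is nonzero exactly when the columns of $Z$ are an $\F_p$-basis of the fibre of $W$. Hence
$$Y:=\{\det Z=1\}$$
is open and closed in $W^b$, and it is an $\SL_b(\F_p)$-torsor over $\A^b$.

\begin{prop}\label{prop:SL}
The geometric monodromy group $G$ of $W$ is $\SL_b(\F_p)$. Equivalently, $Y$ is geometrically
irreducible.
\end{prop}

\begin{proof}
First restrict to the hyperplane $t_{b-1}=0$. There $C(t)$ is upper unitriangular, so the
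monodromy lies in the unitriangular group $U$ of a suitable basis. The superdiagonal entries
of the monodromy are given by the covers $z^p-z=t_i$, $0\le i\le b-2$, which are independent.
So the monodromy group of the restriction maps onto $U/[U,U]$. As $U$ is nilpotent, that group
is $U$. In particular, $G$ contains all transvections with one given centre.

Next work over the open set where no $t_i$ vanishes. By \eqref{eq:W}, if one $z_i$ is zero
then all are. So a nonzero solution has all $z_i\ne0$, and it determines
$t_i=(z_i^p-z_i)/z_{i+1}$. The complement of the zero section is therefore isomorphic to an
open set of $\G_m^b$, and is geometrically irreducible. Thus $G$ is transitive on nonzero
vectors. It follows that $G$ contains all transvections, and these generate $\SL_b(\F_p)$.
\end{proof}

\begin{prop}\label{prop:split}
Let $b\ge3$ be odd and prime to $n$, with $16b^2\le n$. Then there exists $t\in k$ such that
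the kernel of $\Lambda_t$ on $k$ has exactly $p^b$ elements.
\end{prop}

\begin{proof}
The scheme $W^b$ is the scheme $X$ of \eqref{eq:XL} for the $b$ equations
$\Lambda_t(z^{(j)})=0$ in the $b+1$ variables $t,z^{(1)},\ldots,z^{(b)}$. Its ideal is stable
under $\tau$. Write $Z_i$ for the rows of $Z$. In the coordinate ring of $W^b$ we have
$$\tau(\det Z)=\det(Z_1,\ldots,Z_{b-1},Z_0+t_0Z_1)=(-1)^{b-1}\det Z=\det Z.$$
So $Y$ is stable under $\Phi$.

Now $W^b$ is cut out in $\A^{b^2+b}$ by $b^2$ equations of degree at most $p+1$, and $Y$ is
open and closed in it. Since $2p+4\le p^3$, Theorem \ref{thm:betti} gives
$$B(Y,\overline{\Q_\ell})\le3(2p+4)^{2b^2+b}\le p^{6b^2+3b+2}<p^{8b^2}\le\sqrt q.$$
By Proposition \ref{prop:SL}, Corollary \ref{cor:count} applies to $Y$ with $d=1$, and shows
that $\Phi$ has a fixed point on $Y$. This point gives $t\in k$ and zeros
$z^{(1)},\ldots,z^{(b)}\in k$ of $\Lambda_t$ with $\det(\tau^iz^{(j)})=1$. These zeros are
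linearly independent over $\F_p$. The kernel cannot be larger, because $z\mapsto[z]$ embeds it
in a fibre of $W$.
\end{proof}

\begin{thm}\label{thm:sharp}
Let $p$ be any prime and let $n>144$ be prime. Let $S_{\max}$ be the largest value of
$|\sum_{x\in k}\psi_k(F(x,\sigma x))|$, taken over all automorphisms $\sigma$ of $k$ and all
$F\in k[X_1,X_2]$ of degree at most $p^2+p$ for which the summand is not constant. Then
$$p^{\sqrt n/8-1}\ \le\ \frac{S_{\max}}{\sqrt q}\ \le\ 3\,p^{13\sqrt n}.$$
\end{thm}

\begin{proof}
For the upper bound use \eqref{eq:main} with $r=2$. We have $4p(p^2+p)\le p^6$, so
$\delta\le6/n$, and $5\sqrt6<13$.

For the lower bound, let $b$ be the largest odd integer which is at most $\sqrt n/4$. Then
$b\ge3$ and $b>\sqrt n/4-2$. Take $\sigma=\tau_b$, take $t$ from Proposition \ref{prop:split},
and let $V$ be the kernel of $\Lambda_t$. The image of $\Lambda_t$ has dimension $n-b\ge2$
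over $\F_p$. So it contains $y,z$ with $y^pz+yz^p\ne0$: take $y=z\ne0$ if $p$ is odd, and
take $y,z$ distinct and nonzero if $p=2$. Choose $c\in k$ with
$\Trace(c(y^pz+yz^p))\ne0$. Then $\Trace(c\Lambda_t(x)^{p+1})$ vanishes at $0$ and is not
additive. Consequently, for every $v\in k$, the summand of
$$S(v):=\sum_{x\in k}\psi_k\bigl(c\,\Lambda_t(x)^{p+1}+vx\bigr)$$
is not constant. The argument of $\psi_k$ has degree at most $p^2+p$ in $x$ and $\sigma x$.

The function $c\Lambda_t(x)^{p+1}$ is invariant under translation by $V$. So $S(v)$ vanishes
outside the orthogonal complement of $V$, which has $q/p^b$ elements. Since
$\sum_v|S(v)|^2=q^2$, some $v$ has $|S(v)|\ge p^{b/2}\sqrt q$.
\end{proof}

\end{document}
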